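\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\H{\mathbb H}
\def\n{\mathbf n}
\def\1{\mathbf 1}
\def\eps{\varepsilon}
\def\SO{\operatorname{SO}}
\def\supp{\operatorname{supp}}
\def\dist{\operatorname{dist}}
\def\bms{m^{\operatorname{BMS}}}
\def\br{m^{\operatorname{BR}}}
\def\tbms{\tilde m^{\operatorname{BMS}}}
\def\tbr{\tilde m^{\operatorname{BR}}}
\def\W{\mathcal W}
\def\B{\mathcal B}
\def\K{\mathcal K}
\def\C{\mathcal C}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\title[Horospherical flows along the primes]{A prime number theorem for horospherical flows in infinite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

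\begin{document}

\begin{abstract}
Let $\Gamma\subseteq\SO(d+1,1)^\circ$ be Zariski dense and geometrically finite, with critical exponent $\delta>1$. We prove that horospherical orbits in $\SO(d+1,1)^\circ/\Gamma$, sampled at the vectors with prime coordinates, equidistribute toward the Burger-Roblin measure. This holds for every non-closed orbit if $\Gamma$ is convex cocompact, and under an explicit Diophantine condition if there are cusps. We prove the same along every finite complexity system of linear forms in primes. Both results come from an effective equidistribution theorem in which the orbit is weighted by a product of arbitrary bounded functions of linear maps of rank less than $\delta$. This bound on the rank is sharp.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G=\SO(d+1,1)^\circ$ with $d\ge2$, and let $\Gamma\subseteq G$ be a Zariski dense, geometrically finite discrete subgroup, with limit set $\Lambda$ and critical exponent $\delta$. After passing to a subgroup of finite index, we may assume that $\Gamma$ is torsion-free. Then $X=G/\Gamma$ is the frame bundle of a hyperbolic manifold. It carries the frame flow $\{a_s\}$ and the action of the expanding horospherical subgroup $U=\{u_t:t\in\R^d\}$. This paper studies the points $u_\n x$, where $\n\in\Z^d$ has prime coordinates. Lattices are not excluded, but our subject is the case of infinite volume, $\delta<d$.

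In finite volume, non-periodic horocycle orbits equidistribute by the theorem of Dani and Smillie \cite{DS}. Margulis \cite{Mar} asked whether unipotent orbits remain equidistributed when time is restricted to a sparse set such as the primes. Venkatesh \cite{Ven} treated the times $n^{1+\gamma}$ on compact surfaces, for small $\gamma$. Sarnak and Ubis \cite{SU} showed that prime orbits on the modular surface are dense in a set of positive measure. Forni, Kanigowski and Radziwi{\l}{\l} \cite{FKR} proved equidistribution along products of two primes on certain arithmetic surfaces, and Kanigowski and Radziwi{\l}{\l} \cite{KR} obtained density along the primes assuming the Hardy-Littlewood conjecture. For horospherical groups of higher dimension, McAdam \cite{McA} proved density along vectors with almost-prime coordinates.

In infinite volume, the role of the Haar measure is taken by the Burger-Roblin (BR) measure $\br$, see \cite{Bur,Rob,Win}. An orbital integral over $B_T=[-T,T]^d$ must be normalized by $\mu_x(B_T)$, where $\mu_x$ is the Patterson-Sullivan (PS) measure of the orbit $Ux$. Equidistribution in this sense was proved by Mohammadi and Oh \cite{MO2}. It was made effective by Edwards \cite{Edw} for surfaces, and by Tamam and Warren \cite{TW} in all dimensions, under an exponential mixing hypothesis that has since been established \cite{SW,LPS}.

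Sampling such an orbit at primes involves a new difficulty. Only about $T^\delta$ of the $T^d$ integer times in $B_T$ bring the orbit back to a given compact set, so one must count primes in a set that is sparse by a power of $T$. We know of no earlier prime number theorem for an individual orbit in this setting.

When there are cusps we need to limit the speed of excursions into them. Fix $o\in\H^{d+1}$, and let $X_R$ be the compact set of frames based within distance $\log R$ of the image of $o$. We write $x^-$ for the backward endpoint of a frame $x$.

\begin{definition}
The \textbf{excursion rate} of $x\in X$ with $x^-\in\Lambda$ is the infimum $\omega(x)$ of all $c>0$ such that $a_{-s}x\in X_{e^{cs}}$ for all large $s$.
\end{definition}

Thus $\omega(x)<1$ exactly when $x$ is Diophantine in the sense of \cite{TW}. If $\Gamma$ is convex cocompact, then $\omega(x)=0$ whenever $x^-\in\Lambda$, and all other orbits of $U$ are closed. In general $\omega(x)=0$ for $\br$-almost every $x$, by the logarithm law of \cite{SV}.

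Put $\vartheta(n)=\log|n|$ if $|n|$ is prime, and $\vartheta(n)=0$ otherwise. Sums over $\n$ always run over $\Z^d$, and a \emph{box} is a product of intervals. Our main results are the next two theorems.

\begin{theorem}\label{thm:primes}
Assume that $\delta>1$. If $x^-\in\Lambda$ and $\omega(x)<5/12$, then for every $f\in C_c(X)$,
\[
\lim_{T\to\infty}\frac1{\mu_x(B_T)}\sum_{\n\in B_T}\vartheta(n_1)\cdots\vartheta(n_d)\,f(u_\n x)=\br(f).
\]
\end{theorem}

The hypothesis on $\delta$ does not depend on the dimension. So when $d$ is large, the return times may form an extremely thin subset of $\Z^d$.

The theorem of Green, Tao and Ziegler \cite{GT,GTZ} on linear equations in primes also holds along the orbit. Let $P_1,\dots,P_m:\Z^d\to\Z$ be affine forms whose linear parts are nonzero and pairwise non-proportional, and let
\[
\mathfrak S=\prod_p\Big(1-\frac1p\Big)^{-m}\frac{\#\{\n\in(\Z/p\Z)^d:p\nmid P_1(\n)\cdots P_m(\n)\}}{p^d}.
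\]

\begin{theorem}\label{thm:forms}
Assume that $\delta>1$. If $x^-\in\Lambda$ and $\omega(x)<3/8$, then for every $f\in C_c(X)$, uniformly over boxes $\B\subseteq B_T$,
\[
\sum_{\n\in\B}\vartheta(P_1(\n))\cdots\vartheta(P_m(\n))\,f(u_\n x)=\mathfrak S\,\br(f)\,\mu_x(\B)+o(\mu_x(B_T)).
\]
\end{theorem}

The same proof finds primes near limit sets, with no Diophantine condition. Here we regard $\Lambda$ as a subset of $\R^d\cup\{\infty\}$.

\begin{corollary}\label{cor:fractal}
Assume that $\delta>1$ and $\mathfrak S>0$. Let $\mathcal O\subset\R^d$ be a bounded open set meeting $\Lambda$, and let $\eta>0$. For all large real $T$, there are $\gg T^\delta(\log T)^{-m}$ integer points $\n\in T\mathcal O$ within distance $\eta$ of $T\Lambda$ such that every $|P_i(\n)|$ is prime.
\end{corollary}

This applies, for instance, to the Apollonian gasket. Large dilates of the gasket pass arbitrarily close to points $(p,q)$ with prime coordinates, and to points $(p,r)$ for which $p,p+r,\dots,p+100r$ are all prime up to sign. The corollary may be compared with Maynard's theorem \cite{May} on primes in Cantor sets defined by missing digits. That proof uses the digit structure, which limit sets do not have.

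The primes enter our proofs only through their distribution in short intervals. The dynamical statement allows arbitrary weights of the following shape.

\begin{definition}
Assume that $\delta>1$, and let $k$ be the largest integer less than $\delta$. A \textbf{weight of length} $m$ is a function on $\R^d$ of the form
\[
\alpha(t)=\alpha_1(\pi_1t)\cdots\alpha_m(\pi_mt),
\]
where the $\pi_i:\R^d\to\R^k$ are linear and the $\alpha_i:\R^k\to\mathbb C$ are Borel with $|\alpha_i|\le1$. The set of these is denoted by $\W_m$, and $\W_0=\{1\}$.
\end{definition}

No regularity is asked of the $\alpha_i$, and $m$ may be much larger than $d$.

\begin{theorem}\label{thm:orbits}
Assume that $\delta>1$. Let $m\ge0$, $x^-\in\Lambda$ and $0<\theta<1-\omega(x)$. There is $\kappa>0$ such that for every $f\in C_c^\infty(X)$ and all large $T$, the following hold uniformly in $\alpha\in\W_m$.
\begin{enumerate}
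\item We have
\[
\int_{B_T}f(u_tx)\alpha(t)\,dt=\br(f)\int_{B_T}\alpha\,d\mu_x+O\big(T^{-\kappa}\mu_x(B_T)\big).
\]
\item If the $\pi_i$ are fixed integer matrices and $\tau=T^\theta$, then
\[
\sum_{\n\in B_T}f(u_\n x)\alpha(\n)=\br(f)\int\langle\alpha\rangle_\tau\,d\mu_x+O\big(T^{-\kappa}\mu_x(B_T)\big),
\]
where $\langle\alpha\rangle_\tau(t)=\tau^{-d}\sum_{\n\in B_T\cap(t+[0,\tau)^d)}\alpha(\n)$.
\end{enumerate}
\end{theorem}

For $m=0$, part (1) is the effective equidistribution of \cite{TW}. The key step toward Theorem \ref{thm:orbits} is a statement about expanding translates. In it, $\|f\|_\ell$ is the $C^\ell$ norm, for an integer $\ell$ that depends only on $\Gamma$.

\begin{theorem}\label{thm:translates}
Assume that $\delta>1$, and let $m\ge0$. There are $C,\kappa>0$, depending only on $\Gamma$ and $m$, with the following property. Let $R\ge2$ and $y\in X_R$, let $f\in C_c^\infty(X)$ be supported in $X_R$, and let $\alpha\in\W_m$ vanish outside $B_R$. Then for all $s\ge0$ and all $h\in\R^d$ with $|h|\le1$,
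\begin{multline*}
\left|e^{(d-\delta)s}\int f(a_su_ty)\alpha(t)\,dt-\br(f)\int\alpha(t+h)\,d\mu_y(t)\right|\\
\le R^C\|f\|_\ell\,(e^{-\kappa s}+|h|^\kappa).
\end{multline*}
\end{theorem}

The thresholds in these results cannot be lowered, in the following sense.

\begin{proposition}\label{prop:sharp}
Let $\Gamma$ be convex cocompact.
\begin{enumerate}
\item Suppose that $\delta<\delta'<1$ and $x^-\in\Lambda$. There is a set $E\subseteq\Z$, omitting only $O(T^{\delta'})$ integers from $[-T,T]$, such that $u_\n x$ leaves every compact set as $\n\to\infty$ in $E^d$.
\item If $j$ is an integer with $\delta\le j<d$, then Theorem \ref{thm:translates} fails for weights that involve a linear map of rank $j$.
\end{enumerate}
\end{proposition}

By contrast, when $\Gamma$ is convex cocompact and $\delta>1$, Theorem \ref{thm:orbits} shows that restricting to such a set $E^d$ does not change the limit in Theorem \ref{thm:primes}. We do not decide whether Theorem \ref{thm:primes} itself holds for $\delta\le1$, and we obtain nothing for surfaces, where $d=1$.

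To prove Theorem \ref{thm:translates}, we remove the factors of $\alpha$ one at a time by the Cauchy-Schwarz inequality, as in the generalized von Neumann theorem of \cite{GT}. Applied on all of $B_T$, that inequality would lose a factor $T^{d-\delta}$, which is far more than mixing can recover. Instead we difference only by vectors of length at most $H$ in the kernel of one $\pi_i$, and apply the inequality only on the $H$-neighborhood of the return times. This loses $H^{d-\delta}$ and gains $H^{d-k}$, so it succeeds when $k<\delta$. The result is an integral of the same type, with one factor fewer and a new test function on $X$, and we argue by induction.

The use of short van der Corput shifts together with effective equidistribution goes back to Venkatesh \cite{Ven}. The condition $k<\delta$ is the one under which Mohammadi and Oh \cite{MO1} and Maucourant and Schapira \cite{MS} proved that subgroups of $U$ of codimension $k$ are ergodic for $\br$. For a single linear map, Theorem \ref{thm:translates} implies that the projection of the PS measure is absolutely continuous. Results of that kind are due to Algom, Rodriguez Hertz and Wang \cite{ARW} for planar self-conformal measures, and to Jin and Sahlsten \cite{JS} for self-similar ones. The summation over scales in \S\ref{sec:translates} is similar to theirs.

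We quote the results that we need in \S\ref{sec:known} and fix notation in \S\ref{sec:notation}. In \S\ref{sec:poly} we prove equidistribution and nondivergence estimates for smooth weights, with constants that are polynomial in all the data. The induction is carried out in \S\ref{sec:cancel}. Theorem \ref{thm:translates} is proved in \S\ref{sec:translates}, Theorem \ref{thm:orbits} in \S\ref{sec:orbits}, the results on primes in \S\ref{sec:primes}, and Proposition \ref{prop:sharp} in \S\ref{sec:sharp}.

\section{Known Results on Mixing, Nondivergence and Primes}\label{sec:known}

Let $\bms$ be the Bowen-Margulis-Sullivan (BMS) probability measure on $X$. The first result is due to Sarkar and Winter in the convex cocompact case, and to Li, Pan and Sarkar in the presence of cusps.

\begin{theorem}[{\cite[Theorem 1.1]{SW}, \cite[Theorem 1.1]{LPS}}]\label{thm:mixing}
There are $\ell\ge1$ and $\kappa>0$ such that for all $\psi,\varphi\in C_c^\infty(X)$ and $s\ge0$,
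\[
\left|\int\psi(a_sx)\varphi(x)\,d\bms(x)-\bms(\psi)\bms(\varphi)\right|\ll_\Gamma\|\psi\|_\ell\|\varphi\|_\ell\,e^{-\kappa s}.
\]
\end{theorem}

The implied constant does not depend on the supports. We fix such an $\ell$ with $\ell\ge d$.

\begin{theorem}[{\cite[Theorem 4.1 and Corollary 5.5]{TW}}]\label{thm:TW}
There is $\beta>0$ with the following property. Let $x^-\in\Lambda$ and $0<\eps<1-\omega(x)$. For all large $T$ we have $\mu_x(B_{2T})\ll\mu_x(B_T)$, and for all $1\le L\le T^\eps$ and $Q\ge1$,
\[
\mu_x\{t\in B_T:a_{-\log L}u_tx\notin X_Q\}\ll Q^{-\beta}\mu_x(B_T).
\]
\end{theorem}

In \cite{TW} the last bound is stated for the cusp neighborhoods of depth $R$. The form above follows because the rest of $\supp\bms$ lies in $X_{O(e^R)}$. We use Theorem \ref{thm:TW} only in \S\ref{sec:orbits}.

\begin{theorem}[{\cite{Hux}, \cite[Theorem 1.7]{MSTT}}]\label{thm:short}
Let $\tau=T^\theta$ with $5/8<\theta<1$, and let $P_1,\dots,P_m$ be as in Theorem \ref{thm:forms}. Uniformly over boxes $\B\subseteq B_T$ with sides at most $\tau$,
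\[
\sum_{\n\in\B}\vartheta(P_1(\n))\cdots\vartheta(P_m(\n))=\mathfrak S\,|\B|+o(\tau^d).
\]
If the $P_i$ are the $d$ coordinates, then $\mathfrak S=1$ and it suffices that $7/12<\theta<1$.
\end{theorem}

The last assertion is Huxley's prime number theorem in short intervals. The result of Matom\"aki, Shao, Tao and Ter\"av\"ainen is stated for the von Mangoldt function, for convex subsets of $(T,T+\tau]^d$, and uniformly for forms with constant terms $O(T)$. To obtain the version above, translate $\B$ by an integer vector, sum over the signs of the $P_i$, and discard the proper prime powers, which contribute $O(\tau^{d-1}T^{1/2+o(1)})$.

\section{Notation and Preliminaries}\label{sec:notation}

The hypothesis $\delta>1$ is not used in \S\ref{sec:notation} or \S\ref{sec:poly}. Throughout, $R\ge2$. In \S\S\ref{sec:notation}--\ref{sec:translates}, the letter $\kappa$ denotes a positive constant, and $O(1)$ in an exponent denotes a finite constant. These may change from line to line, and depend only on $\Gamma$ and $m$. Multiplicative constants are absorbed into $R^{O(1)}$.

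\subsection{The Group and Tame Functions}
We let $G$ act on the right on row vectors $\xi=(\xi_0,\dots,\xi_{d+1})$, preserving the form
\[
\langle\xi,\zeta\rangle=\xi_0\zeta_{d+1}+\xi_{d+1}\zeta_0-\xi_1\zeta_1-\dots-\xi_d\zeta_d.
\]
Let $e_+$ and $e_-$ be the first and last basis vectors, and take $o=(e_++e_-)/\sqrt2$. Put
\[
a_s=\begin{pmatrix}e^s&&\\&I&\\&&e^{-s}\end{pmatrix},\qquad
u_t=\begin{pmatrix}1&t&\frac12|t|^2\\&I&t^{T}\\&&1\end{pmatrix},\qquad v_t=u_t^{T}.
\]
Then $a_su_ta_{-s}=u_{e^st}$ and $a_sv_ta_{-s}=v_{e^{-s}t}$. Let $A=\{a_s\}$, and let $M\cong\SO(d)$ be the subgroup fixing $e_+$ and $e_-$. For $b\in Ma_s$ we write $s(b)=s$, and define $b\cdot t$ by $bu_tb^{-1}=u_{b\cdot t}$. This action of $MA$ is transitive on $\R^d\setminus\{0\}$.

The operator norm satisfies $\|g\|=\|g^{-1}\|=e^{\dist(o,og)}$. Hence
\[
X_R=\{g\Gamma:\|g\|\le R\},\qquad gX_R\subseteq X_{\|g\|R},\qquad\|u_t\|\ll(1+|t|)^2.
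\]
The norm $\|\psi\|_\ell$ is the largest supremum of a derivative of $\psi$ of order at most $\ell$, along a fixed basis of the Lie algebra acting on the left.

\begin{definition}
A function $\psi\in C_c^\infty(X)$ is \textbf{$R$-tame} if $\supp\psi\subseteq X_R$ and $\|\psi\|_\ell\le R$. A function $w\in C_c^\infty(\R^d)$ is \textbf{$R$-tame} if $\supp w\subseteq B_R$ and $\|w\|_{C^\ell}\le R$.
\end{definition}

Sums and products of two $R$-tame functions are $R^{O(1)}$-tame. If $\psi$ is $R$-tame, then the function $\psi\circ g:x\mapsto\psi(gx)$ is $(R\|g\|)^{O(1)}$-tame.

\subsection{Patterson-Sullivan Measures}
We identify $\partial\H^{d+1}$ with the set $S$ of vectors of Euclidean length one in the positive light cone. The endpoints $g^\pm$ of $g\in G$ are the directions of $e_\pm g$. The PS density at $o$ is a finite non-atomic measure $\nu$ on $S$ with support $\Lambda$, see \cite{Sul1,Sul2}. Its conformality means that
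\[
\int F(\xi\gamma)\,d\nu(\xi)=\int F\,d\nu
\]
for every $\gamma\in\Gamma$ and every continuous function $F$ on the cone that is homogeneous of degree $-\delta$. Define measures on $\R^d$ by
\[
d\mu_g(t)=\|e_+u_tg\|^\delta\,d\nu((u_tg)^+),\qquad d\mu_g^-(t)=\|e_-v_tg\|^\delta\,d\nu((v_tg)^-).
\]
Equivalently, for $w\in C_c(\R^d)$,
\begin{equation}\label{eq:cone}
\mu_g(w)=\int\tilde w(\xi g^{-1})\,d\nu(\xi),\qquad\text{where}\quad\tilde w(\zeta)=\zeta_0^{-\delta}\,w\Big(\frac{\zeta_1}{\zeta_0},\dots,\frac{\zeta_d}{\zeta_0}\Big),
\end{equation}
and $\tilde w=0$ on the ray through $e_-$. So $\mu_g$ depends only on $x=g\Gamma$, it varies continuously with $x$, and
\begin{equation}\label{eq:scale}
\mu_{u_hx}(w)=\int w(t-h)\,d\mu_x(t),\qquad\mu_{a_sx}(w)=e^{\delta s}\int w(e^st)\,d\mu_x(t).
\end{equation}
Fix a smooth $\phi$ with $\1_{B_1}\le\phi\le\1_{B_2}$, and put $D_L(z)=\int\phi(t/L)\,d\mu_z(t)$. Define $D_L^-$ in the same way from $\mu_z^-$.

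\begin{lemma}\label{lem:mass}
There are $c_0>0$ and $c_1\ge1$ such that the following hold for all $z\in X_R$ and $L\ge1$.
\begin{enumerate}
\item $\mu_z(B_{c_1R})\ge c_0R^{-\delta}$.
\item The function $D_L$ is smooth, and its derivatives of order at most $\ell$ at $z$ are bounded by $(RL)^{O(1)}$. In particular, $\mu_z(B_L)\le(RL)^{O(1)}$.
\end{enumerate}
The same is true of $\mu_z^-$ and $D_L^-$.
\end{lemma}

\begin{proof}
Write $z=g\Gamma$ with $\|g\|\le R$. For $\xi\in S\setminus\{g^-\}$, write $\zeta=\xi g^{-1}=\zeta_0e_+u_t$. Then
\[
R^{-1}\le\|\zeta\|=\zeta_0(1+|t|^2/2)\le R,\qquad\zeta_0=\langle\xi,e_-g\rangle\ge R^{-1}\langle\xi,g^-\rangle.
\]
Since $\nu$ is not a point mass and $S$ is compact, there is $c_0>0$ such that for every $g$, the set of $\xi$ with $\langle\xi,g^-\rangle\ge c_0$ has measure at least $c_0$. On this set $|t|\ll R$ and $\zeta_0\le R$, which gives (1) by \eqref{eq:cone}.

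If $t\in B_{2L}$, then $\zeta_0\gg(RL^2)^{-1}$. So (2) follows by differentiating \eqref{eq:cone} under the integral sign. The argument for $\mu^-$ is symmetric.
\end{proof}

By \eqref{eq:scale} and Lemma \ref{lem:mass}, for $L\ge1$ we have
\begin{equation}\label{eq:upper}
\mu_x(B_{LT})\le(RL)^{O(1)}T^\delta\qquad\text{whenever }a_{-\log T}x\in X_R.
\end{equation}

\subsection{The BMS and BR Measures}
Let $db$ be a Haar measure on $MA$. For any $g\in G$, the lifts of $\bms$ and $\br$ to $G$ have the following standard product forms, on open sets of full measure (see \cite{Rob,Win} and \cite[\S3]{TW}):
\begin{align}
d\tbms(v_rbu_tg)&=d\mu^-_{bu_tg}(r)\,e^{\delta s(b)}\,db\,d\mu_g(t),\label{eq:prod1}\\
d\tbms(u_tbv_rg)&=d\mu_{bv_rg}(t)\,e^{-\delta s(b)}\,db\,d\mu_g^-(r),\label{eq:prod2}\\
d\tbr(u_tbv_rg)&=dt\,e^{-\delta s(b)}\,db\,d\mu_g^-(r).\label{eq:prod3}
\end{align}
The measure $\bms$ is finite \cite{Sul2}, and we scale $\nu$ so that $\bms(X)=1$. The measure $\br$ is $U$-invariant, and
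\begin{equation}\label{eq:brscale}
\br(\psi\circ b)=e^{(\delta-d)s(b)}\br(\psi)\qquad\text{for }b\in MA.
\end{equation}
For Borel $\Xi\ge0$ on $X\times\R^d$, we have
\begin{equation}\label{eq:transport}
\iint\Xi(y,t)\,d\mu_y(t)\,d\br(y)=\iint\Xi(u_{-t}z,t)\,dt\,d\bms(z).
\end{equation}
Indeed, the analogous identity on $G$ is Fubini's theorem on each $U$-orbit, by \eqref{eq:prod2} and \eqref{eq:prod3}. It descends to $X$ after inserting a function $\chi\ge0$ with $\sum_\gamma\chi(g\gamma)=1$, since every left translate of $\chi$ has the same property.

Taking $\Xi(y,t)=\1_{B_{c_1R}}(t)$ and using Lemma \ref{lem:mass}(1), we get
\begin{equation}\label{eq:brvol}
\br(X_R)\le R^{O(1)}.
\end{equation}
We fix once and for all a non-negative $\Phi\in C_c^\infty(X)$ with $\br(\Phi)=1$.

\section{Equidistribution and Nondivergence with Polynomial Constants}\label{sec:poly}

The first two results of this section are versions of the theorems on translates in \cite{MO2,TW}, and rest on the thickening argument of Margulis \cite{Mar2}. We give the proofs because the induction in \S\ref{sec:cancel} needs polynomial dependence on the support of the test function.

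\begin{proposition}\label{prop:PS}
Let $y\in X_R$, let $w$ be $R$-tame, and let $\Theta\in C_c^\infty(X)$. For all $s\ge0$,
\[
\left|\int\Theta(a_su_ty)w(t)\,d\mu_y(t)-\bms(\Theta)\mu_y(w)\right|\le R^{O(1)}\|\Theta\|_\ell\,e^{-\kappa s}.
\]
\end{proposition}

\begin{proof}
Write $y=g\Gamma$ with $\|g\|\le R$, and let $0<\eta\le1$. Choose a smooth $J\ge0$ on $MA$, supported within distance $\eta$ of the identity, with $\int J(b)e^{\delta s(b)}db=1$ and $\|J\|_{C^\ell}\ll\eta^{-O(1)}$. By Lemma \ref{lem:mass}, there is $L=R^{O(1)}$ such that $D_L^-(bu_ty)\ge R^{-O(1)}$ for $b\in\supp J$ and $t\in B_R$. Define $\varphi$ on $G$ by
\[
\varphi(v_rbu_tg)=\frac{w(t)J(b)\phi(r/L)}{D_L^-(bu_ty)},
\]
and by zero off this open cell.

The first row and the first column of $v_rbu_t$ are $e^{s(b)}(1,t,|t|^2/2)$ and $e^{s(b)}(1,r,|r|^2/2)^T$. So $r$, $b$ and $t$ are rational functions of the matrix, with denominators bounded below on the support. Together with Lemma \ref{lem:mass}, this shows that $\varphi$ is smooth, with derivatives of order at most $\ell$ bounded by $(R/\eta)^{O(1)}$.

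The support of $\varphi$ consists of elements of norm $R^{O(1)}$, and by comparing volumes there are $R^{O(1)}$ elements of $\Gamma$ of such norm. Hence $\varphi_\Gamma(g'\Gamma)=\sum_\gamma\varphi(g'\gamma)$ satisfies $\|\varphi_\Gamma\|_\ell\le(R/\eta)^{O(1)}$.

By \eqref{eq:prod1}, $\bms(\varphi_\Gamma)=\mu_y(w)$. Since $a_sv_rbu_t=v_{e^{-s}r}\,b\,a_su_t$, the same formula gives
\begin{multline*}
\left|\int\Theta(a_sx)\varphi_\Gamma(x)\,d\bms(x)-\int\Theta(a_su_ty)w(t)\,d\mu_y(t)\right|\\
\le R^{O(1)}\|\Theta\|_1(\eta+e^{-s}).
\end{multline*}
Apply Theorem \ref{thm:mixing} to the first integral, and take $\eta$ to be a small positive power of $e^{-s}$.
\end{proof}

\begin{proposition}\label{prop:leb}
Let $T\ge1$ and $a_{-\log T}x\in X_R$, and let $\psi$ and $w$ be $R$-tame. Then
\[
\left|\int\psi(u_tx)w(t/T)\,dt-\br(\psi)\int w(t/T)\,d\mu_x(t)\right|\le R^{O(1)}T^{\delta-\kappa}.
\]
\end{proposition}

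\begin{proof}
Let $L=c_1R$. By Lemma \ref{lem:mass}, the functions $\psi_1=\psi/D_L$ and
\[
\Theta(z)=\int\psi_1(u_{-h}z)\phi(h/L)\,dh
\]
are $R^{O(1)}$-tame. By \eqref{eq:transport}, $\bms(\Theta)=\br(\psi)$. Writing $\psi=\psi_1D_L$ and using \eqref{eq:scale},
\[
\int\psi(u_tx)w(t/T)\,dt=\iint\psi_1(u_{t-h}x)\phi(h/L)\,w\Big(\frac{t-h}T\Big)\,dh\,d\mu_x(t).
\]
By \eqref{eq:upper}, replacing $w((t-h)/T)$ with $w(t/T)$ costs at most $R^{O(1)}T^{\delta-1}$. With $y=a_{-\log T}x$, what remains is
\[
\int\Theta(u_tx)w(t/T)\,d\mu_x(t)=T^\delta\int\Theta(a_{\log T}u_ty)w(t)\,d\mu_y(t),
\]
and Proposition \ref{prop:PS} applies.
\end{proof}

The next lemma measures the return times at an intermediate scale $\rho$. We write $|\cdot|$ for Lebesgue measure.

\begin{lemma}\label{lem:returns}
Let $a_{-\log T}x\in X_R$, $1\le\rho\le T$ and $Q>0$. Then
\begin{equation}\label{eq:ret1}
\big|\{t\in B_{2RT}:a_{-\log\rho}u_tx\in X_Q\}\big|\le(RQ)^{O(1)}T^\delta\rho^{d-\delta},
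\end{equation}
and
\begin{multline}\label{eq:ret2}
\big|\{t\in B_{2RT}:u_tx\in X_R,\ a_{-\log\rho}u_tx\notin X_Q\}\big|\\
\le R^{O(1)}T^\delta\big(Q^{-\kappa}+(\rho/T)^\kappa\big).
\end{multline}
\end{lemma}

\begin{proof}
The set in \eqref{eq:ret1} is empty if $Q<1$. Otherwise, each of its points $t$ satisfies $\mu_x(t+B_{2c_1Q\rho})\gg Q^{-\delta}\rho^\delta$, by Lemma \ref{lem:mass}(1) and \eqref{eq:scale}. Integrating over $t$ and using \eqref{eq:upper} gives \eqref{eq:ret1}.

For \eqref{eq:ret2}, convolve $\1_{X_{2Q}}$ with a fixed bump function on $G$ to obtain a smooth $\chi_Q$ with $\1_{X_Q}\le\chi_Q\le\1_{X_{4Q}}$ and $\|\chi_Q\|_\ell\ll1$. Fix $Q_0$ with $\bms(\chi_{Q_0})>0$. For $Q\ge4Q_0$, apply Theorem \ref{thm:mixing} with
\[
\psi=\chi_{Q'}(1-\chi_Q),\qquad\varphi=\chi_{Q_0},\qquad e^s=Q/4Q_0.
\]
The integrand vanishes identically, so letting $Q'\to\infty$ gives $\bms(1-\chi_Q)\ll Q^{-\kappa}$. This bound is trivial for smaller $Q$. Proposition \ref{prop:PS}, with $\Theta=\chi_{Q/4}$ and $w(t)=\phi(t/R)$, now shows that for $y\in X_R$ and $s\ge0$,
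\begin{equation}\label{eq:escape}
\mu_y\{t\in B_R:a_su_ty\notin X_Q\}\le R^{O(1)}(Q^{-\kappa}+e^{-\kappa s}).
\end{equation}

Let $t$ lie in the set in \eqref{eq:ret2}. Then $\mu_x(t+B_{c_1R})\ge c_0R^{-\delta}$, and every $t'\in t+B_{c_1R}$ satisfies $a_{-\log\rho}u_{t'}x\notin X_{Q_1}$, where $Q_1=QR^{-O(1)}$. By Fubini's theorem, the set has measure at most
\[
R^{O(1)}\mu_x\{t'\in B_{(2+c_1)RT}:a_{-\log\rho}u_{t'}x\notin X_{Q_1}\}.
\]
Rescale by $T$, and apply \eqref{eq:escape} with $y=a_{-\log T}x$ and $e^s=T/\rho$.
\end{proof}

\section{Cancellation Against Weights}\label{sec:cancel}

From now until \S\ref{sec:sharp} we assume that $\delta>1$, so that $1\le k\le d-1$. The sets $\W_m$ are invariant under translations and dilations of $\R^d$. We have $\W_m\W_{m'}\subseteq\W_{m+m'}$, and the indicator function of a box lies in $\W_d$. Differencing does not increase the length of a weight:
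\begin{equation}\label{eq:diff}
\alpha\in\W_m\quad\Longrightarrow\quad\alpha(\cdot+h)\,\overline\alpha\in\W_m.
\end{equation}
This section proves the following estimate.

\begin{proposition}\label{prop:main}
Let $T\ge1$ and $a_{-\log T}x\in X_R$. Let $\psi$ and $w$ be $R$-tame, with $\br(\psi)=0$. Then for every $\alpha\in\W_m$,
\[
\left|\int\psi(u_tx)\alpha(t)w(t/T)\,dt\right|\le R^{O(1)}T^{\delta-\kappa}.
\]
\end{proposition}

We first split $\psi$ into a part that is small along the orbit and a part whose correlations are integrable. Fix a real smooth function $\phi_1$ supported in $B_1$, with integral one and with vanishing moments of orders $1,\dots,d-1$. For $r\ge1$, put
\[
\psi^\flat=\int(\psi\circ u_{rv})\,\phi_1(v)\,dv,\qquad\psi^\sharp=\psi-\psi^\flat.
\]
If $\psi$ is $R$-tame, then both parts are $(Rr)^{O(1)}$-tame.

\begin{lemma}\label{lem:flat}
Under the hypotheses of Proposition \ref{prop:main}, if $1\le r\le T^{1/2}$, then
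\[
\int_{B_{RT}}|\psi^\flat(u_tx)|\,dt\le R^{O(1)}T^\delta r^{-\kappa}.
\]
\end{lemma}

\begin{proof}
Let $Q\ge1$. Suppose first that $a_{-\log r}u_tx\in X_Q$. Proposition \ref{prop:leb}, applied at the point $u_tx$ and the scale $r$, gives
\[
|\psi^\flat(u_tx)|\le(RQ)^{O(1)}r^{\delta-d-\kappa}.
\]
By \eqref{eq:ret1}, such $t$ contribute at most $(RQ)^{O(1)}T^\delta r^{-\kappa}$.

For any other $t$ and any $v\in B_1$, the point $a_{-\log r}u_{t+rv}x$ lies outside $X_{cQ}$, where $c>0$ depends only on $d$. Bound $|\psi^\flat|$ by the corresponding average of $|\psi|$ and apply \eqref{eq:ret2}. These $t$ contribute at most $R^{O(1)}T^\delta(Q^{-\kappa}+(r/T)^\kappa)$. Take $Q$ to be a small positive power of $r$.
\end{proof}

\begin{lemma}\label{lem:sharp}
Let $\psi$ be $R$-tame, and put $\C^\sharp(h)=\br\big((\psi^\sharp\circ u_h)\,\overline{\psi^\sharp}\big)$. For every proper subspace $V\subset\R^d$,
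\[
\int_V|\C^\sharp(h)|\,dh\le(Rr)^{O(1)}.
\]
\end{lemma}

\begin{proof}
Let $\C(h)=\br((\psi\circ u_h)\overline\psi)$. By \eqref{eq:brscale}, for $b\in MA$,
\[
\C(b\cdot h)=e^{(d-\delta)s(b)}\int\psi(bu_hz)\,\overline{\psi(bz)}\,d\br(z).
\]
For $b$ near the identity, the derivatives of the right hand side in $b$ of order at most $d$ are bounded by $R^{O(1)}$. This bound is uniform in $h$, by \eqref{eq:brvol}.

If $h\ne0$, the map $b\mapsto b\cdot h/|h|$ has a smooth local section near $h/|h|$, with derivatives bounded independently of $h$. So the function $v\mapsto\C(|h|v)$ has derivatives of order $d$ bounded by $R^{O(1)}$ at $v=h/|h|$. That is,
\begin{equation}\label{eq:symbol}
|\nabla^d\C(h)|\le R^{O(1)}|h|^{-d}.
\end{equation}

Let $\lambda$ be the unit mass at the origin minus $\phi_1(v)\,dv$. Since $\br$ is $U$-invariant,
\[
\C^\sharp(h)=\iint\C(h+rv-rv')\,d\lambda(v)\,d\lambda(v').
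\]
Thus $|\C^\sharp|\le R^{O(1)}$ everywhere. The measure $\lambda$ annihilates polynomials of degree less than $d$. So for $|h|\ge4\sqrt d\,r$, Taylor's theorem and \eqref{eq:symbol} give $|\C^\sharp(h)|\le R^{O(1)}r^d|h|^{-d}$. This is integrable at infinity on $V$, because $\dim V<d$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
We use induction on $m$. The case $m=0$ is Proposition \ref{prop:leb}. Let $m\ge1$, and suppose that the proposition holds for $m-1$, for all $R$, $\psi$ and $w$. Let
\[
H=T^\eps,\qquad Q=T^{\eps^2},\qquad r=T^{\eps^3},
\]
where $0<\eps<1/2$ will be chosen last. None of the exponents $O(1)$ and $\kappa$ in Steps 1--3 depends on $\eps$.

\medskip
\noindent\textbf{Step 1: Average along the kernel of the last linear map.}

By Lemma \ref{lem:flat}, replacing $\psi$ with $\psi^\sharp$ changes the integral by at most $R^{O(1)}T^\delta r^{-\kappa}$. Write $\alpha(t)=\alpha'(t)\alpha_m(\pi_mt)$ with $\alpha'\in\W_{m-1}$, and put
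\[
F(t)=\psi^\sharp(u_tx)\,\alpha'(t)\,w(t/T).
\]
Choose a subspace $V\subseteq\ker\pi_m$ of dimension $d-k$. Let $V_H$ be its Euclidean ball of radius $H$, which has volume $|V_H|\asymp H^{d-k}$, and let
\[
F_H(t)=\frac1{|V_H|}\int_{V_H}F(t+h)\,dh.
\]
This function is supported in $B_{2RT}$. Since $\alpha_m\circ\pi_m$ is $V$-invariant,
\[
\left|\int\alpha_m(\pi_mt)F(t)\,dt\right|=\left|\int\alpha_m(\pi_mt)F_H(t)\,dt\right|\le\int|F_H|\,dt.
\]

\noindent\textbf{Step 2: Restrict to a set of small measure.}

Let $E=\{t\in B_{2RT}:a_{-\log H}u_tx\in X_Q\}$. By \eqref{eq:ret1},
\begin{equation}\label{eq:E}
|E|\le(RQ)^{O(1)}T^\delta H^{d-\delta}.
\end{equation}
If $t\in B_{2RT}\setminus E$ and $h\in V_H$, then $a_{-\log H}u_{t+h}x\notin X_{cQ}$, where $c>0$ depends only on $d$. Since $\psi^\sharp$ is $(Rr)^{O(1)}$-tame, \eqref{eq:ret2} gives
\begin{equation}\label{eq:offE}
\int_{\R^d\setminus E}|F_H|\,dt\le(Rr)^{O(1)}T^\delta\big(Q^{-\kappa}+(H/T)^\kappa\big).
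\end{equation}
On $E$ we use the Cauchy-Schwarz inequality and expand the square:
\begin{equation}\label{eq:CS}
\left(\int_E|F_H|\,dt\right)^2\le\frac{|E|}{|V_H|}\int_{V_{2H}}\left|\int F(t+h)\overline{F(t)}\,dt\right|dh.
\end{equation}

\noindent\textbf{Step 3: Apply the induction hypothesis.}

Fix $h\in V_{2H}$. Then $F(t+h)\overline{F(t)}=\psi_h(u_tx)\,\alpha'_h(t)\,w_h(t/T)$, where
\[
\psi_h=(\psi^\sharp\circ u_h)\,\overline{\psi^\sharp},\qquad\alpha'_h=\alpha'(\cdot+h)\,\overline{\alpha'},\qquad w_h=w(\cdot+h/T)\,\overline w.
\]
Here $\alpha'_h\in\W_{m-1}$ by \eqref{eq:diff}, and $w_h$ is $R^{O(1)}$-tame. The function $\psi_h-\C^\sharp(h)\Phi$ has BR-integral zero and is $(RrH)^{O(1)}$-tame, so the induction hypothesis applies to it. We bound the contribution of $\C^\sharp(h)\Phi$ trivially, using \eqref{eq:ret1} with $\rho=1$. This yields
\[
\left|\int F(t+h)\overline{F(t)}\,dt\right|\le R^{O(1)}T^\delta|\C^\sharp(h)|+(RrH)^{O(1)}T^{\delta-\kappa}.
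\]
Insert this bound, Lemma \ref{lem:sharp} and \eqref{eq:E} into \eqref{eq:CS}. We obtain
\begin{equation}\label{eq:onE}
\left(\int_E|F_H|\,dt\right)^2\le(RrQ)^{O(1)}T^{2\delta}\big(H^{k-\delta}+H^{O(1)}T^{-\kappa}\big).
\end{equation}

\noindent\textbf{Step 4: Choose the scales.}

By Step 1, \eqref{eq:offE} and \eqref{eq:onE}, the integral in the proposition is at most $R^{O(1)}T^\delta$ times
\[
T^{-\kappa\eps^3}+T^{O(\eps^3)-\kappa\eps^2}+T^{O(\eps^2)-(\delta-k)\eps/2}+T^{O(\eps)-\kappa}.
\]
Since $k<\delta$, all four exponents are negative once $\eps$ is small enough in terms of $\Gamma$ and $m$. This completes the induction.
\end{proof}

\section{Proof of Theorem \ref{thm:translates}}\label{sec:translates}

We may assume that $\|f\|_\ell=1$. For $\psi\in C_c^\infty(X)$, let $\sigma_s^\psi$ be the measure $e^{(d-\delta)s}\psi(a_su_ty)\,dt$ on $\R^d$. Put $w(t)=\phi(t/2R)$, which equals one on $B_{2R}$. Proposition \ref{prop:main}, with $T=e^s$ and $x=a_sy$, says that if $\psi$ is $R^{O(1)}$-tame and $\br(\psi)=0$, then
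\begin{equation}\label{eq:zero}
|\sigma_s^\psi(\alpha w)|\le R^{O(1)}e^{-\kappa s}\qquad\text{for all }\alpha\in\W_m.
\end{equation}

\noindent\textbf{Step 1: Sum over scales.}

Let $\Psi=\Phi-e^{d-\delta}\,\Phi\circ a_1$. Then $\br(\Psi)=0$ by \eqref{eq:brscale}, and
\[
\sigma_s^\Phi-\sigma_{s+1}^\Phi=\sigma_s^\Psi.
\]
By Proposition \ref{prop:leb}, the positive measures $\sigma_s^\Phi$ converge weakly to $\mu_y$ as $s\to\infty$. Summing \eqref{eq:zero} for $\Psi$ over $s,s+1,s+2,\dots$ therefore gives
\begin{equation}\label{eq:telescope}
|\sigma_s^\Phi(\alpha w)-\mu_y(\alpha w)|\le R^{O(1)}e^{-\kappa s}
\end{equation}
for every $\alpha\in\W_m$ whose factors are continuous.

A Borel factor $\alpha_i$ is a limit of continuous functions bounded by one, almost everywhere for the image under $\pi_i$ of the finite measure $w\cdot(\sigma_s^\Phi+\mu_y)$. By dominated convergence, \eqref{eq:telescope} holds for all $\alpha\in\W_m$.

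Now let $\alpha$ vanish outside $B_R$. Applying \eqref{eq:zero} to $f-\br(f)\Phi$, and using \eqref{eq:brvol} and \eqref{eq:telescope}, we obtain the theorem for $h=0$.

\medskip
\noindent\textbf{Step 2: Translate the weight.}

Let $0<|h|\le1$ and $s'\ge0$. The density of $\sigma_{s'}^\Phi$ has Lipschitz constant $O(e^{(d+1-\delta)s'})$, which is $O(e^{ds'})$. Hence
\[
|\sigma_{s'}^\Phi(\alpha(\cdot+h))-\sigma_{s'}^\Phi(\alpha)|\le R^{O(1)}e^{ds'}|h|.
\]
Take $e^{s'}=|h|^{-1/(2d)}$, and apply \eqref{eq:telescope} to $\alpha$ and to $\alpha(\cdot+h)$. This gives
\[
|\mu_y(\alpha(\cdot+h))-\mu_y(\alpha)|\le R^{O(1)}|h|^\kappa,
\]
and the theorem follows. \qed

\section{Proof of Theorem \ref{thm:orbits}}\label{sec:orbits}

To cover Corollary \ref{cor:fractal} at the same time, we work in either of two situations:
\begin{itemize}
\item[(A)] $x$ is fixed, $x^-\in\Lambda$, $0<\theta<1-\omega(x)$, and $N=\mu_x(B_T)$;
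\item[(B)] $x=a_{\log T}y$ for a fixed $y\in X$, $0<\theta<1$, and $N=T^\delta$.
\end{itemize}
In both, $\mu_x(B_{4T})\ll N$ for large $T$, by Theorem \ref{thm:TW} or \eqref{eq:upper}. We put $\tau=T^\theta$. From now on $\kappa$ may also depend on $\theta$ and $\omega(x)$. Implied constants may depend on $f$ and on the fixed point $x$ or $y$, but never on the functions $\alpha_i$.

\begin{proposition}\label{prop:global}
Let $f\in C_c^\infty(X)$. In either situation, for all large $T$, all $\alpha\in\W_m$ vanishing outside $B_{2T}$, and all $h\in B_\tau$,
\[
\left|\int f(u_tx)\alpha(t)\,dt-\br(f)\int\alpha(t+h)\,d\mu_x(t)\right|\ll T^{-\kappa}N.
\]
\end{proposition}

\begin{proof}
In situation (B), this is Theorem \ref{thm:translates} rescaled by $T$. In situation (A), choose $\theta<\eps<1-\omega(x)$. Put $L=T^\eps$ and $Q=T^c$, where $0<c<1-\eps$ is small.

Cover $B_{2T}$ by the half-open cubes $\K$ of a grid of side $L$, and let $\K^+=\K+B_L$. Let $\Delta_\K$ be the difference in the proposition with $\alpha$ replaced by $\alpha\1_\K\in\W_{m+d}$. Call $\K$ \emph{good} if there is $t_\K\in\K^+$ with $a_{-\log L}u_{t_\K}x\in X_Q$, and \emph{bad} otherwise.

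By Lemma \ref{lem:mass}(1), there is a constant $c_f$ such that $|f(u_tx)|\ll\mu_x(t+B_{c_f})$. So for large $T$, every cube satisfies $|\Delta_\K|\ll\mu_x(\K^+)$. The sets $\K^+$ have bounded overlap, and Theorem \ref{thm:TW} gives
\[
\sum_{\K\text{ bad}}|\Delta_\K|\ll\mu_x\{t\in B_{4T}:a_{-\log L}u_tx\notin X_Q\}\ll Q^{-\beta}N.
\]

For a good cube, substitute $t=t_\K+Lt'$ and apply Theorem \ref{thm:translates} at the point $a_{-\log L}u_{t_\K}x$, with $e^s=L$ and $R=O(Q)$. This gives
\[
|\Delta_\K|\ll Q^{O(1)}L^\delta(\tau/L)^\kappa.
\]
By Lemma \ref{lem:mass}(1), the box $t_\K+B_{c_1QL}$ has $\mu_x$-measure at least $c_0Q^{-\delta}L^\delta$. These boxes lie in $B_{4T}$ and have overlap $O(Q^d)$, so there are $O(Q^{d+\delta}L^{-\delta}N)$ good cubes. The total error is therefore
\[
O\big(Q^{-\beta}N+Q^{O(1)}T^{-\kappa(\eps-\theta)}N\big).
\]
For small $c$, this has the required form.
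\end{proof}

Part (1) of Theorem \ref{thm:orbits} is the case $h=0$, applied to $\alpha\1_{B_T}$. We now prove part (2) in both situations, with error $O(T^{-\kappa}N)$. The sum over integer points can itself be encoded in the weight. For small $\eta>0$, put
\[
\tilde\alpha=\sum_{\n\in B_T}\alpha(\n)\,\1_{\n+B_\eta}.
\]
Suppose that $\eta$ is small in terms of the integer matrices $\pi_i$. For $t\in\n+B_\eta$, the vector $\pi_i\n$ is then the integer point $[\pi_it]$ nearest to $\pi_it$. Hence
\[
\tilde\alpha(t)=\prod_{i=1}^m\alpha_i([\pi_it])\prod_{j=1}^d\1_{(\Z\cap[-T,T])+[-\eta,\eta]}(t_j),
\]
so that $\tilde\alpha\in\W_{m+d}$.

By Lemma \ref{lem:mass}(1), only $O(\mu_x(B_{4T}))=O(N)$ points $\n\in B_T$ have $u_\n x$ in a given compact set. Since $f$ is Lipschitz,
\[
\sum_{\n\in B_T}f(u_\n x)\alpha(\n)=(2\eta)^{-d}\int f(u_tx)\tilde\alpha(t)\,dt+O(\eta N).
\]
Apply Proposition \ref{prop:global} to $\tilde\alpha$, and average over $h\in[0,\tau)^d$. Only $O(\tau^{d-1})$ of the cubes $\n+B_\eta$ meet the boundary of $t+[0,\tau)^d$, so
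\[
(2\eta\tau)^{-d}\int_{[0,\tau)^d}\tilde\alpha(t+h)\,dh=\langle\alpha\rangle_\tau(t)+O\big(\tau^{-1}\1_{B_{2T}}(t)\big).
\]
It follows that
\[
\sum_{\n\in B_T}f(u_\n x)\alpha(\n)=\br(f)\int\langle\alpha\rangle_\tau\,d\mu_x+O\big((\eta+\eta^{-d}T^{-\kappa}+\tau^{-1})N\big).
\]
Taking $\eta=T^{-\kappa/(d+1)}$ completes the proof. \qed

\section{Proof of Theorems \ref{thm:primes} and \ref{thm:forms}}\label{sec:primes}

In situation (A), the hypothesis on $\omega(x)$ lets us choose $\theta<1-\omega(x)$ in the range allowed by Theorem \ref{thm:short}. In situation (B), take $\theta=3/4$. We claim that in either situation, for $f\in C_c(X)$ and uniformly over boxes $\B\subseteq B_T$,
\begin{equation}\label{eq:final}
\sum_{\n\in\B}\prod_{i=1}^m\vartheta(P_i(\n))\,f(u_\n x)=\mathfrak S\,\br(f)\,\mu_x(\B)+o(N).
\end{equation}
This contains both theorems.

Suppose first that $f$ is smooth. For large $T$, the function
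\[
\alpha(\n)=\1_\B(\n)\prod_{i=1}^m\frac{\vartheta(P_i(\n))}{2\log T}
\]
is the restriction to $\Z^d$ of a weight in $\W_{m+d}$ whose linear maps are fixed integer matrices of rank one. By Theorem \ref{thm:short}, uniformly in $t$,
\[
(2\log T)^m\langle\alpha\rangle_\tau(t)=\mathfrak S\,\tau^{-d}\int_{[0,\tau)^d}\1_\B(t+h)\,dh+o(1),
\]
and the left hand side and the main term both vanish outside $B_{2T}$.

Next apply Proposition \ref{prop:global} to the function $\Phi$ and the weight $\1_\B$, once with $h$ and once with $0$, and subtract. This gives
\[
\int\1_\B(t+h)\,d\mu_x(t)=\mu_x(\B)+O(T^{-\kappa}N)\qquad\text{for }h\in B_\tau.
\]
Hence $(2\log T)^m\int\langle\alpha\rangle_\tau\,d\mu_x=\mathfrak S\mu_x(\B)+o(N)$. The error in Theorem \ref{thm:orbits}(2) is still $o(N)$ after multiplication by $(2\log T)^m$, so \eqref{eq:final} follows.

For $f\in C_c(X)$, fix a non-negative $\chi\in C_c^\infty(X)$ that equals one near $\supp f$. For every $\eta>0$ there is $f'\in C_c^\infty(X)$ with $|f-f'|\le\eta\chi$. Since $\vartheta\ge0$, we obtain \eqref{eq:final} for $f$ from the cases of $f'$ and $\chi$. \qed

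\begin{proof}[Proof of Corollary \ref{cor:fractal}]
Identify $t\in\R^d$ with the boundary point $u_t^+$, so that $\supp\mu_{e\Gamma}=\Lambda\cap\R^d$. For $x=a_{\log T}\Gamma$, the support of $\mu_{u_\n x}$ is $T(\Lambda\cap\R^d)-\n$.

Consider the set of $z\in X$ for which $\mu_z$ gives positive mass to the open ball of radius $\eta$ about the origin. It is open, and it has positive BR measure by \eqref{eq:transport}. Choose $f\in C_c(X)$ supported in this set, with $0\le f\le1$ and $\br(f)>0$. Choose also a box $\B_0\subseteq\mathcal O$ whose interior meets $\Lambda$, and $c\ge1$ with $\B_0\subseteq B_c$.

Apply \eqref{eq:final} in situation (B), with $cT$ in place of $T$, with $y=a_{-\log c}\Gamma$, and with $\B=T\B_0$. Since $\mu_x(T\B_0)=T^\delta\mu_{e\Gamma}(\B_0)$, the sum is $\gg T^\delta$. Each nonzero term is $O((\log T)^m)$ and comes from a point of the required kind.
\end{proof}

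\section{Proof of Proposition \ref{prop:sharp}}\label{sec:sharp}

(1) For small $c>0$, let $Z$ be the set of $\n\in\Z^d\setminus\{0\}$ such that $u_\n x\in X_{|\n|_\infty^c}$. The points $a_{-\log T}x$, $T\ge1$, stay in a compact set. So \eqref{eq:ret1}, with $\rho=1$ and $Q\asymp T^c$, shows that
\[
\#(Z\cap B_T)\ll T^{\delta+O(c)}.
\]
This is $O(T^{\delta'})$ if $c$ is small. Let $E=\Z\setminus\{\pm|\n|_\infty:\n\in Z\}$. Then $E$ omits $O(T^{\delta'})$ integers from $[-T,T]$. Moreover $E^d$ is disjoint from $Z$, which proves the claim.

\medskip
(2) Choose $y$ and $R$ with $\mu_y(B_R)>0$, and let $Y=B_R\cap\supp\mu_y$. On compact sets, $\mu_y$ is comparable to the $\delta$-dimensional Hausdorff measure on its support \cite{Sul1}.

We claim that $\pi(Y)$ is Lebesgue null for some orthogonal projection $\pi$ onto a $j$-dimensional subspace. This is clear if $\delta<j$. If $\delta=j$, it follows from the Besicovitch-Federer theorem \cite[Theorem 18.1]{Mat} once we know that $Y$ is purely $j$-unrectifiable.

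Suppose that it is not. Then there is $t\in Y$ at which $\supp\mu_y$ has an approximate tangent $j$-plane \cite[Chapter 15]{Mat}. By \eqref{eq:scale}, every limit of the measures $\mu_{a_su_ty}$ as $s\to\infty$ is supported in a $j$-plane. Since $(u_ty)^+\in\Lambda$ and $\Gamma$ is convex cocompact, the points $a_su_ty$ accumulate at some $z\in X$. So $\mu_z$ is supported in a $j$-plane, and $\Lambda$ lies in a $j$-sphere. As $j<d$, this contradicts Zariski density, and the claim follows.

Now let $\alpha=\1_{B_R}\cdot(\1_{\pi(Y)}\circ\pi)$. This function vanishes Lebesgue almost everywhere, so $\int\Phi(a_su_ty)\alpha(t)\,dt=0$ for every $s$. On the other hand, $\br(\Phi)\mu_y(\alpha)=\mu_y(B_R)>0$. \qed

\end{document}
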